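\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\P{\mathbf P}
\def\E{\mathbf E}
\def\Q{\mathbf Q}
\def\EE{\mathbb E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\Exc{\mathcal E}
\def\Haus{\mathcal H^\varphi}
\def\eps{\epsilon}
\def\lra{\leftrightarrow}
\def\p{\partial}
\def\var{\operatorname{var}}

\title{Large deviations for noise sensitivity and the exact\\
Hausdorff measure of exceptional times for percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dynamical critical site percolation on the triangular lattice, the times at
which the origin percolates are known to form a set of dimension $31/36$. We
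prove that the exact Hausdorff gauge of this set is
$t^{31/36}(\log\log(1/t))^{5/24}$, and that the corresponding Hausdorff measure
is a deterministic multiple of the local time of Hammond, Pete and Schramm. The
main tool is a form of noise sensitivity that survives any change of measure
whose entropy is not too large. It also shows that a square stays crossed for
$T$ correlation times with probability $\exp(-T^{2/3+o(1)})$. To make the gauge
explicit, we prove that the critical one-arm probability is within constant
factors of $R^{-5/48}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let the sites of the triangular lattice be open or closed with probability
$1/2$, independently, and let each site change its state at the times of its own
Poisson process of rate $1/2$. The resulting stationary process
$(\omega_t)_{t\in\mathbb R}$ is dynamical critical percolation, introduced by
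H\"aggstr\"om, Peres and Steif~\cite{HaPS} and independently by Benjamini. Write
$\Exc$ for the set of times at which the open cluster of the origin is infinite.
A fixed time a.s.\ does not belong to $\Exc$. The main theorem of Schramm and
Steif~\cite{SS} is that there are nevertheless times with an infinite cluster,
and they placed the Hausdorff dimension of the set of such times in
$[1/6,31/36]$. Garban, Pete and Schramm~\cite{GPS} proved that it equals
$31/36$. Tassion and Vanneuville~\cite{TV} gave a second proof, and also found
the dimensions for two and three arms.

The set $\Exc$ carries a natural measure. Let $\Lambda_r$ be the box of radius
$r$, let $0\lra R$ be the event that an open path joins the origin to the
boundary of $\Lambda_R$, and let $\alpha(R)$ be its probability. The limit
\[
M_r(\omega):=\lim_{R\to\infty}
\P\bigl[0\lra R\bigm|\omega|_{\Lambda_r}\bigr]\big/\alpha(R)
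\]
is the density on $\Lambda_r$ of Kesten's incipient infinite
cluster~\cite{KIIC}. Hammond, Pete and Schramm~\cite{HPS} showed that the
measures $M_r(\omega_s)\,ds$ converge to a measure $\mu$, the {\bf local time}
on $\Exc$. They asked whether $\mu$ is the Hausdorff measure of $\Exc$ in some
gauge~\cite[Question 2.7]{HPS}. Our main result says that it is, and identifies
the gauge. Set
\[
\varphi(t):=t^{31/36}\,\bigl(\log\log(1/t)\bigr)^{5/24}
\]
for small $t>0$, and let $\Haus$ be the associated Hausdorff measure.

\begin{theorem}\label{t.main}
There is a constant $a_*\in(0,\infty)$ such that a.s.
\[
\Haus(\Exc\cap B)=a_*\,\mu(B)\qquad\text{for every Borel set }B\subset\mathbb R.
\]
In particular, a.s.\ the set of times in $[0,1]$ at which there is an infinite
open cluster has positive and $\sigma$-finite $\Haus$-measure.
\end{theorem}

The range of a stable subordinator of index $31/36$ has the same dimension, but
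in its gauge the power of the iterated logarithm is $5/36$ \cite{TW}. The larger
power $5/24$ comes from the following tail estimate. Throughout, $c$ and $C$ are
positive constants whose values may change, and $\asymp$ means equality up to
such constants.

\begin{theorem}\label{t.tail}
For all $t\in(0,1]$ and $\lambda\ge1$,
\[
c\,t^{5/36}\exp(-C\lambda^{24/5})\le\P\bigl[\mu[0,t]\ge\lambda\,t^{31/36}\bigr]
\le C\,t^{5/36}\exp(-c\lambda^{24/5}).
\]
\end{theorem}

Here is a heuristic explanation. During a time $t$, crossings at scales below
\[
\ell(t):=t^{-4/3}
\]
hardly change, while those at larger scales are refreshed many times. Cut
$\Lambda_L$ into squares of side $\ell=\ell(t)$ and bias each of them towards
being open by an amount $(\ell/L)^{3/4}$. The bias lasts for the whole time $t$,
and it is enough to make scale $L$ supercritical. Its entropy is only
$(L/\ell)^2(\ell/L)^{3/2}=(L/\ell)^{1/2}$. Doing this at all scales between
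$\ell$ and $L$ multiplies the local time by $(L/\ell)^{5/48}$. Thus entropy $n$
buys a factor $n^{5/24}$. Most of our work goes into proving that nothing is
cheaper.

The same estimates apply to the persistence of a crossing, whose correlation
time in $\Lambda_r$ is $r^{-3/4}$.

\begin{theorem}\label{t.persist}
For integer $r$ and $2\le T\le r^{3/4}$, the probability that $\Lambda_r$ has an
open left-right crossing at all times in $[0,Tr^{-3/4}]$ lies between
$\exp(-C\,T^{2/3}\log^{3/2}T)$ and $C\exp(-c\,T^{2/3})$.
\end{theorem}

Hammond, Mossel and Pete~\cite{HMP} proved that this probability decays faster
than any power of $T$. The exponent $2/3$ is a heuristic prediction of those
authors.

Our dynamical arguments express everything in terms of $\alpha$. Lawler, Schramm
and Werner~\cite{LSW} proved that $\alpha(R)=R^{-5/48+o(1)}$, which is too rough
to make the gauge explicit. Schramm~\cite[Problem 3.1]{Sch} asked for arm
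estimates up to constants. Du, Gao, Li and Zhuang~\cite{DGLZ} obtained them for
half-plane and polychromatic arms, and left the one-arm event open. We supply
this case.

\begin{theorem}\label{t.onearm}
For $R\ge1$ we have $\alpha(R)\asymp R^{-5/48}$.
\end{theorem}

Several of the ideas used below have a history. Controlling the four-arm event
by means of itself is Kesten's method~\cite{K87}, which was brought to noise
sensitivity in~\cite{TV}. Spending relative entropy one coordinate at a time is
due to Marton~\cite{Mar}, and we combine it with a Calder\'on--Zygmund stopping
rule. The passage from tail bounds to a gauge follows the scheme of Taylor and
Wendel~\cite{TW}. For the analogous problem of an exact gauge for SLE curves,
see~\cite{OAI}.

Section~\ref{s.back} lists the results that we quote, and Section~\ref{s.piv}
gives a geometric estimate on pivotal squares. Section~\ref{s.ent} contains the
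entropy estimate and the upper bounds of Theorems~\ref{t.tail}
and~\ref{t.persist}. The lower bounds are in Section~\ref{s.low}.
Theorem~\ref{t.main} is proved in Section~\ref{s.haus}, and some questions
follow in Section~\ref{s.open}. The appendix proves Theorem~\ref{t.onearm}. That
theorem enters the body of the paper only through the relations
\begin{equation}\label{e.explicit}
\alpha(\ell(t))\asymp t^{5/36},\qquad
t/\alpha(n^2\ell(t))\asymp t^{31/36}n^{5/24}.
\end{equation}

\section{Percolation background and notation}\label{s.back}

We use oblique coordinates, in which the sites form $\mathbb Z^2$. Then $|x|$ is
the maximum norm, a square is a lattice rhombus,
$\Lambda(x,r):=\{y:|y-x|\le r\}$ and $\Lambda_r:=\Lambda(0,r)$. For $r\ge1$, an
arm in the annulus $\Lambda(x,R)\setminus\Lambda(x,r)$ is a monochromatic path
joining its innermost and outermost layers. The event $A_k(x;r,R)$ asks for an
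open arm if $k=1$, for three disjoint arms not all of one color if $k=3$, for
four arms of alternating colors if $k=4$, and for two disjoint occurrences of
$A_3(x;r,R)$ if $k=6$. It is the sure event when $R<r+1$. Its probability is
$\alpha_k(r,R)$. We identify events with their indicators, and write $P_s$ for
the semigroup of the dynamics.

\medskip\noindent{\bf Arm probabilities.}
The $\alpha_k$ are quasi-multiplicative: $\alpha_k(r,R)\asymp
\alpha_k(r,\rho)\,\alpha_k(\rho,R)$ for $r\le\rho\le R$, and
$\alpha_k(r,2r)\ge c$; see \cite{K87,SS,Nol}. By \cite{DGLZ} and \cite{LSW}, for
$1\le r\le R$,
\begin{equation}\label{e.arms}
\alpha_3(r,R)\asymp\Bigl(\frac rR\Bigr)^{2/3},\quad
\alpha_4(r,R)\asymp\Bigl(\frac rR\Bigr)^{5/4},\quad
\alpha_1(r,R)\asymp\frac{\alpha(R)}{\alpha(r)}\ge c\Bigl(\frac rR\Bigr)^{1/9}.
\end{equation}
Reimer's inequality~\cite{Rei}, which holds for every product measure, gives
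$\alpha_6\le\alpha_3^2$.

\medskip\noindent{\bf Noise sensitivity.}
By \cite[Theorem 1.4]{TV}, for $k\in\{1,3,4,6\}$,
\begin{equation}\label{e.TV}
\|P_sA_k(x;r,R)\|_2\le C\,\alpha_k(r,R)\qquad\text{if }r\ge\ell(s)\vee1.
\end{equation}

\medskip\noindent{\bf Near-critical percolation.}
By \cite{K87} and \eqref{e.arms}, the correlation length is comparable to
$|p-1/2|^{-4/3}$. We use the following parts of Kesten's theory; see also
\cite[Sections 6 and 7]{Nol}.
\begin{enumerate}
\item[(K1)] Under any product measure whose parameters are within
$\lambda R^{-3/4}$ of $1/2$, the event $A_k(x;u,v)$ has probability at most
$C_\lambda\alpha_k(u,v)$ for $v\le R$.
\item[(K2)] At parameter $(1/2+\lambda R^{-3/4})\wedge1$, the probability of a
closed arm between radii $R$ and $2R$ tends to $0$ as $\lambda\to\infty$,
uniformly in $R$.
\item[(K3)] Let $t\le1$. The sites that are open throughout $[0,t]$, and those
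that are open at some time in $[0,t]$, form two percolations with parameters
$1/2+O(t)$. Up to scale $\ell(t)$, both satisfy the Russo--Seymour--Welsh (RSW)
bounds and have one-arm probabilities comparable to the critical ones.
\item[(K4)] The expected number of pivotal sites for $0\lra R$ is at most
$CR^{3/4}\alpha(R)$.
\end{enumerate}
The Harris inequality holds for increasing functions of the whole process
\cite[Lemma 1.9]{HPS}.

\medskip\noindent{\bf Local time.}
For each bounded interval $I$, the martingale $\int_IM_r(\omega_s)\,ds$
converges to $\mu(I)$ a.s.\ and in $L^2$ \cite[Theorem 1.6]{HPS}. The measure
$\mu$ is carried by the closed set $\Exc$; see \cite{HPS} and
\cite[Section 5]{SS}. For $t\le1$ we have
\begin{equation}\label{e.weak}
\frac1{\alpha(R)}\int_0^t1\{0\lra R\text{ in }\omega_s\}\,ds
\ \longrightarrow\ \mu[0,t]\qquad\text{weakly in }L^2\text{ as }R\to\infty.
\end{equation}
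Indeed, the left side is bounded in $L^2$ by \cite[Section 5]{SS}, and its
conditional expectation given the process in $\Lambda_r$ tends to
$\int_0^tM_r(\omega_s)\,ds$.

\section{Pivotal squares}\label{s.piv}

To weaken boundary effects, we average over radii. For $k\in\{1,3,4\}$ and
$R\ge2r$, let $f_k(x;r,R)$ be the average of $A_k(x;r',R')$ over independent
uniform $r'\in[r,5r/4]$ and $R'\in[3R/4,R]$. Thus
\[
A_k(x;r,R)\le f_k(x;r,R)\le A_k(x;5r/4,3R/4).
\]
For a set $B$ of sites, $\nabla_Bf(\omega)$ denotes the oscillation of $f$ over
all configurations that agree with $\omega$ off $B$.

We shall measure $\nabla_Bf$ in several ways. A {\bf product norm} is a
monotone, positively homogeneous and subadditive functional $\|\cdot\|$ on
nonnegative functions of finitely many sites, such that $\|1\|=1$ and
$\|gg'\|\le\|g\|\,\|g'\|$ whenever $g$ and $g'$ depend on disjoint sets.

\begin{lemma}\label{l.piv}
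Let $1\le b\le r\le R/2$ and $K\ge1$. Suppose that a product norm satisfies
\begin{equation}\label{e.hyp}
\begin{gathered}
\|A_3(y;u,v)\|\le K(u/v)^{13/20},\qquad\|A_4(y;u,v)\|\le K(u/v)^{5/4},\\
\|A_6(y;u,v)\|\le K(u/v)^{13/10}
\end{gathered}
\end{equation}
for all $y$ and $b\le u\le v\le R$. Let $B$ be a square of side $b$ containing a
site $y$ with $\rho:=|y-x|\in(r,R]$. Then for $k\in\{1,3,4\}$,
\[
\|\nabla_Bf_k(x;r,R)\|\le CK^3\,(b/\rho)^{5/4}\,
\|A_k(x;2r,\rho/2)\|\,\|A_k(x;2\rho,R/2)\|.
\]
\end{lemma}

\begin{proof}
Fix $r',R'$ and suppose that $B$ is pivotal for $A_k(x;r',R')$. The annuli of
the two events on the right avoid $B$, so both events occur. This suffices if
$b>\rho_0:=\rho/100$. Otherwise, let $d$ be the distance from $\rho$ to
$\{r',R'\}$, truncated so as to lie in $[b,\rho_0]$. We claim that for some
$e\in\{b,2b,4b,\dots\}$ with $e\le\rho$ the following event occurs:
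\begin{align}
&A_4(y;b,e/2)\cap A_6(y;2e,d/2)\cap A_3(y;2d,\rho_0)&&\text{if }e\le d,\label{e.near}\\
&A_4(y;b,d/2)\cap A_3(y;2d,e\wedge\rho_0)\cap A_3(y;2e,\rho_0)&&\text{if }e>d.\label{e.far}
\end{align}

For $k=4$, the event $A_4(x;r',R')$ says that at least four interfaces cross the
large annulus. If at most two interface strands cross the annulus $(y;b,d/2)$,
then $B$ has no effect on how interfaces are connected. If at most one strand
crosses the part of $(y;2d,\rho_0)$ that lies in the large annulus, then an
interface entering along this strand ends on the nearby boundary component,
whatever the state of $B$. In both cases $B$ is not pivotal. The latter region
is cut open by the boundary, so two strands in it give three alternating arms.
Hence \eqref{e.far} holds with the largest $e$.

For $k=1,3$, up to an exchange of colors, $B$ is pivotal for the existence of
one open arm or of two disjoint open arms. Consider the second case. With $B$
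open there are disjoint open arms $\gamma_1,\gamma_2$. By Menger's theorem there
is a site $z$ such that every open arm meets $B\cup\{z\}$. So some circuit
around the annulus is closed off $B\cup\{z\}$. One of the arms, say $\gamma_1$,
avoids $z$, and therefore meets the circuit in $B$. Choose $e$ with
$e<|z-y|\le2e$, taking the smallest or the largest allowed value if there is
none. An annulus around $B$ of outer radius at most $\rho_0$ which avoids $z$ is
crossed twice by the circuit and at least once by $\gamma_1$. This gives the
events $A_3$. The first and last crossings by $\gamma_1$ of the annulus in the
event $A_4$ lie in different open clusters of that annulus, since otherwise an
open arm would avoid $B\cup\{z\}$. This gives $A_4$. Finally, $(y;2e,d/2)$ is
crossed twice by each of $\gamma_1$, $\gamma_2$ and the circuit, which gives
$A_6$. The case of one arm is the same, without $z$ and with the largest $e$.
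The claim follows.

By \eqref{e.hyp}, the norms of these events sum over $e$ to at most
\[
CK^3\Bigl(\frac bd\Bigr)^{5/4}\Bigl(\frac d\rho\Bigr)^{13/20}
\Bigl(\sum_{e\le d}(e/d)^{1/20}+\log\frac\rho d\Bigr)
\le CK^3\Bigl(\frac bd\Bigr)^{5/4}\Bigl(\frac d\rho\Bigr)^{1/2}.
\]
They depend only on $\Lambda(y,\rho_0)$, which is disjoint from the two annuli
in the statement. Over the choice of $r',R'$, the probability that $d\le u$ is
at most $Cu/\rho$. Summing over dyadic ranges of $d$ gives
$CK^3(b/\rho)^{5/4}\sum_d(d/\rho)^{1/4}$, as required.
\end{proof}

\begin{corollary}\label{c.piv}
Let $f=f_k(x;r,R)$ with $k\in\{1,3,4\}$.
\begin{enumerate}
\item[(i)] If $r\ge b:=\ell(s)\vee1$, then
$\|P_sf-\E f\|_2\le C(b/r)^{1/4}\alpha_k(r,R)$.
\item[(ii)] If $k=1$, $t\le1$ and $S\subset[0,t]$ is a fixed Borel set, then
$\var\int_Sf(\omega_s)\,ds\le Ct^2(\ell(t)/r)^{1/2}\alpha_1(r,R)^2$.
\item[(iii)] Under a measure as in {\rm(K1)}, the mean of $\nabla_{\{y\}}f$ is
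at most $C_\lambda|y-x|^{-5/4}\alpha_k(r,R)$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $r\le2b$, then (i) follows from \eqref{e.TV}. Otherwise, tile the plane by
squares $B$ of side $\lceil b\rceil$. The Efron--Stein inequality gives
$\var P_sf\le\sum_B\|P_s\nabla_Bf\|_2^2$. By \eqref{e.TV}, Lemma~\ref{l.piv}
applies to the product norm $\|P_sg\|_2$. So the sum is at most
$C\alpha_k(r,R)^2\sum_\rho(\rho/b)^2(b/\rho)^{5/2}$, where $\rho\ge r$ is
dyadic. This proves (i).

For $k=1$, the bound in (i) also holds when $r<b$, since then
$\|P_sf\|_2\le C\alpha_1(b,R)\le C(b/r)^{1/9}\alpha_1(r,R)$. The covariance of
$f(\omega_0)$ and $f(\omega_{2s})$ is $\var P_sf$, and
$\ell(s)^{1/2}=s^{-2/3}$ is integrable. This gives (ii). For (iii), apply the
lemma with $b=1$, using the mean as the product norm.
\end{proof}

\section{Noise sensitivity under a change of measure}\label{s.ent}

\subsection{The entropy estimate}

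Fix an integer $J\ge0$ and numbers $L\ge2^J$, $R\ge2L$ and $\vartheta\in[1,2]$.
Set $\tau_j:=\vartheta2^{-3j/4}$, so that $\ell(\tau_j)\le2^j$. Let
$V\supset\Lambda_R$ be a square whose side is a power of $2$. For $v\in V$
define
\[
\xi_{0,v}:=\omega_{-\tau_0}(v),\qquad
\xi_{j,v}:=\omega_{-\tau_j}(v)-\omega_{-\tau_{j-1}}(v)\bmod2\quad(1\le j\le J).
\]
These bits are independent, and we call $(\xi_{j,v})_{v\in V}$ {\bf layer} $j$.
On $V$, the configuration $\omega_0$ is the sum modulo $2$ of the layers and of
an independent final noise, namely the flips during $(-\tau_J,0]$. Off $V$ it
consists of independent fair bits. The same recipe turns any other random array
$\xi$ into a configuration $\omega$.

\begin{proposition}\label{p.ent}
There is an absolute constant $\eta_*>0$ with the following property. Let $\Q$
be any law of $\xi$, and let $h_j$ be the relative entropy with respect to $\P$
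of layer $j$ given the earlier layers, averaged under $\Q$. Let
$\eta_0,\dots,\eta_J>0$ have sum at most $\eta\le\eta_*$. Then
$f=f_1(0;L,R)$ satisfies
\[
\E_\Q f(\omega)\le\E f+C\,(\eta+W^{0.99})\,\alpha_1(L,R),\qquad
W:=\sum_{j=0}^J\eta_j^{-2}\,(2^j/L)^{1/2}\,h_j.
\]
\end{proposition}

We first treat perturbations whose entropy is well spread in space. The
remaining entropy will be confined to a set of dimension $3/5$. Since $3/5$ is
less than the three-arm exponent, an outermost circuit tends to miss such a set.

\subsection{Tame controls}

The {\bf dyadic squares} are obtained from $V$ by repeated subdivision into
four. Order $V$ so that each dyadic square is an interval, and list the bits
layer by layer as $\xi_1,\dots,\xi_N$. A {\bf control} is a random sequence of
bits $\xi_1,\dots,\xi_N$ adapted to a filtration $(\F_i)$ on a finite
probability space, with $\F_0$ trivial. The final noise is always independent of
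it. We write $\EE$ for expectation under a control. The {\bf cost} $c_i$ is the
relative entropy of the conditional law of $\xi_i$ given $\F_{i-1}$ with respect
to its law under $\P$. Let $c_j(D)$ be the total cost of the bits of layer $j$
at sites of $D$. A control is {\bf tame} if a.s.
\begin{equation}\label{e.quota}
c_j(D)\le\kappa_j(\rho):=\eta_j^2\,(\rho/2^j)^{1/2}\,w(\rho)^2,\qquad
w(\rho):=\min(\rho/L,L/\rho)^{1/20},
\end{equation}
for every $j$ and every dyadic square $D$ of side $\rho\ge2^j$.

For a function $g$ of the configuration, let $F_g(i)$ be
$\E[g(\omega_0)\mid\xi_1,\dots,\xi_i]$, computed under $\P$ and evaluated at the
controlled bits. For $i\le m\le N$ and $p\ge1$, set
\[
\|g\|_{i,m,p}:=\sup_{\text{tame controls}}
\bigl\|\,\EE[F_g(m)\mid\F_i]\,\bigr\|_p .
\]
Put $q:=100$, and abbreviate $\|g\|_{i,p}:=\|g\|_{i,i,p}$ and
$\|g\|^*_i:=\|g\|_{i,N,q}$.

\begin{lemma}\label{l.prod}
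Each $\|\cdot\|_{i,m,p}$ is a product norm.
\end{lemma}

\begin{proof}
Only the product inequality needs an argument. Let $g,g'$ depend on disjoint
sets $S,S'$. We define $U_l$, a function of the values and costs of those of the
first $l$ bits whose sites are in $S$, by backward induction from $U_m=F_g(m)$.
If the site of bit $l$ is not in $S$, let $U_{l-1}=U_l$. Otherwise let $U_{l-1}$
be the supremum of $\|U_l\|_{L^{p_l}(\nu)}$ over all laws $\nu$ for bit $l$
whose cost, together with the earlier costs in $S$, respects \eqref{e.quota}.
Here $p_l=p$ for $l\le i$ and $p_l=1$ for $l>i$. Nearly optimal choices of $\nu$
define a tame control, so $U_0\le\|g\|_{i,m,p}$. Define $U'_l$ in the same way.
At each step at most one of $U,U'$ changes. So under any tame control the
conditional $L^{p_l}$ norm of $U_lU'_l$ given $\F_{l-1}$ is at most
$U_{l-1}U'_{l-1}$. Since $F_{gg'}=F_gF_{g'}$, iteration gives
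$\|gg'\|_{i,m,p}\le U_0U_0'$.
\end{proof}

A {\bf block} $B$ consists of the bits of some layer $j$ in a dyadic square of
side $2^j$. We also write $B$ for that square. The block occupies an interval
$(B^-,B^+]$ of indices. For $f=f_k(x;r,R)$, set
\[
\bar c_B:=\EE[c_j(B)\mid\F_{B^-}],\qquad G_B:=F_{\nabla_Bf}(B^-).
\]
Changing the bits of $B$ changes $\omega$ only in $B$. Hence, as a function of
these bits, $F_f(B^+)$ has oscillation at most $G_B$, and its $\P$-average is
$F_f(B^-)$. By the chain rule and convexity, the conditional law of these bits
given $\F_{B^-}$ has relative entropy at most $\bar c_B$. Pinsker's inequality
therefore bounds the drift:
\begin{equation}\label{e.drift}
\bigl|\EE[F_f(B^+)\mid\F_{B^-}]-F_f(B^-)\bigr|\le\sqrt{\bar c_B}\,G_B.
\end{equation}
The rest of the increment is a martingale difference bounded by $G_B$. Blocks
that miss the annulus have $G_B=0$ and will be ignored. For the others, let
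$\rho_B$ be as in Lemma~\ref{l.piv}.

\begin{lemma}\label{l.sum}
Consider a tame control and a family of blocks of sides at most $b\le r$.
Suppose that $\|G_B\|_q\le\Xi\,(2^j/\rho_B)^{5/4}$ whenever $B$ in the family
has side $2^j$. Then
\[
\Bigl(\sum_B\|G_B\|_q^2\Bigr)^{1/2}\le C\,\Xi\,(b/r)^{1/4},\qquad
\Bigl\|\sum_B\sqrt{\bar c_B}\,G_B\Bigr\|_q\le C\,\Xi\,\eta.
\]
\end{lemma}

\begin{proof}
Group the blocks by their layer $j$ and by the dyadic range $[\rho,2\rho)$ of
$\rho_B$. A group has at most $C(\rho/2^j)^2$ members, so for one group the
first expression is at most $C\Xi(2^j/\rho)^{1/4}$. Summing over groups gives
the first bound.

By \eqref{e.quota}, the total cost of a group is a.s.\ at most
$\kappa:=C\kappa_j(\rho)$. Within the group, let $S_B^2$ be the sum of
$G_{B'}^2$ over the blocks up to and including $B$, and let $S$ be the last
$S_B$. Then $\sum G_B^2/S_B\le2S$, and so
\[
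2\sum\sqrt{\bar c_B}\,G_B\le\kappa^{-1/2}\sum\bar c_BS_B+2\kappa^{1/2}S.
\]
As $S_B$ is $\F_{B^-}$-measurable, the dual form of Doob's inequality gives
$\|\sum\bar c_BS_B\|_q\le q\|\sum c_j(B)S_B\|_q\le q\kappa\|S\|_q$. The group
thus contributes at most $C\kappa^{1/2}\|S\|_q\le C\Xi\eta_jw(\rho)$. Now sum
over $j$ and $\rho$.
\end{proof}

\begin{lemma}\label{l.tame}
If $\eta_*$ is small enough, then the following hold.
\begin{enumerate}
\item[(i)] If $i$ is the end of layer $j$ and $2^j\le u\le v$, then
$\|A_3(x;u,v)\|_i^*\le C(u/v)^{13/20}$.
\item[(ii)] For every $i$ and $u\ge2^J$, we have
$\|A_1(x;u,v)\|^*_i\le C\alpha_1(u,v)$.
\item[(iii)] Under every tame control, $f=f_1(0;L,R)$ satisfies
$\EE f(\omega)\le\E f+C\eta\,\alpha_1(L,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta_3=13/20$ and $\beta_4=6/5$. By \eqref{e.arms}, we can fix $M\ge2$
with $\E f_k(x;r,Mr)\le M^{-\beta_k}/2$ for $k=3,4$ and all $r$. Set
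$\eps:=(2M^2)^{-2q}$. By Corollary~\ref{c.piv}(i), fix $K_0$ so that these
functions satisfy $\|P_{\tau_j}f-\E f\|_2\le\eps/2$ when $r\ge K_02^j$. Fix
$\Gamma$ so that $\Gamma\alpha_k(r,2r)\ge1$ and
$\E f_k(x;r,R)\le(\Gamma-1)\alpha_k(r,R)$ for $k=1,4$. A large constant $K_1$
will be chosen below, and until then $C$ does not depend on it.

We show by induction that if $i$ is the end of a block of side $b$, then
\begin{align}
\|A_k(x;r,Mr)\|_{i,2q}&\le M^{-\beta_k}&&(k=3,4,\quad r\ge K_0b),\label{e.ia}\\
\|A_k(x;r,v)\|_{i,q}&\le\Gamma\alpha_k(r,v)&&(k=1,4,\quad v\ge r\ge K_1b).\label{e.ib}
\end{align}
Both are clear for $i=0$, with $b=1$.

First note what they imply. Multiplying \eqref{e.ia} over disjoint annuli gives
$\|A_k(x;u,v)\|_{i,2q}\le C(u/v)^{\beta_k}$ for $b\le u\le v$. Given the first
$i$ bits, the $\P$-law of $\omega_0$ is a product measure. So
$F_{A_6}(i)\le F_{A_3}(i)^2$ by Reimer's inequality. For four arms, use the
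exponent $6/5$ below radius $K_1b$ and \eqref{e.ib} above it. It follows that
\begin{equation}\label{e.K}
\|\cdot\|_{i,q}\text{ satisfies \eqref{e.hyp} with }K=CK_1^{1/20}.
\end{equation}

Now assume \eqref{e.ia} and \eqref{e.ib} at all earlier ends of blocks. To prove
\eqref{e.ib}, we may assume that $v\ge2r$, and we take $f=f_k(x;r,v)$. By
Lemma~\ref{l.piv}, \eqref{e.K} and quasi-multiplicativity, Lemma~\ref{l.sum}
applies to the blocks up to $i$ with $\Xi=CK_1^{3/20}\alpha_k(r,v)$. Using
Burkholder's inequality for the martingale part of $F_f(i)$ and \eqref{e.drift}
for the drift, we get
\[
\|F_f(i)\|_q\le\E f+CK_1^{3/20}\bigl(K_1^{-1/4}+\eta\bigr)\alpha_k(r,v).
\]
Choosing $K_1$ large and then $\eta_*$ small gives \eqref{e.ib}.

To prove \eqref{e.ia}, take $f=f_k(x;r,Mr)$, for which $\Xi=CK_1^{3/20}$ will
do. Let $\Psi(l)$ be the conditional $\P$-expectation of $|F_f(i)-\E f|$ given
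the first $l$ bits. The absolute value is $1$-Lipschitz, so $\Psi(B^+)$ also has
oscillation at most $G_B$ in the bits of $B$. Thus \eqref{e.drift} holds for
$\Psi$. By Jensen's inequality and the choice of $K_0$, we have
$\Psi(0)\le\eps/2$. Hence, for small $\eta_*$,
\begin{equation}\label{e.L1}
\EE|F_f(i)-\E f|\le\eps/2+CK_1^{3/20}\eta\le3\eps/4.
\end{equation}
As $0\le f\le1$, this gives $\|F_f(i)-\E f\|_{2q}\le\eps^{1/(2q)}=M^{-2}/2$, and
\eqref{e.ia} follows. The induction is complete, and $K_1$ is now an absolute
constant.

For (i), take $f=f_3(x;r,Mr)$ with $r\ge K_02^j$. By \eqref{e.drift}, the $L^1$
distance between $\EE[F_f(N)\mid\F_i]$ and $F_f(i)$ is at most
$\EE\sum_B\sqrt{\bar c_B}G_B$. Blocks of side at most $r$ contribute at most
$C\eta$, by Lemma~\ref{l.sum}. In a layer $j'$ with $2^{j'}>r$, boundedly many
blocks meet the annulus, and each has $G_B\le1$ and $\bar c_B\le\eta_{j'}^2$.
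These layers also contribute at most $C\eta$. So, for small $\eta_*$,
\eqref{e.L1} shows that $\EE[F_f(N)\mid\F_i]$ is within $\eps$ of $\E f$ in
$L^1$. As before, $\|f\|_i^*\le M^{-13/20}$, and we multiply over disjoint
annuli.

Discarding the radii between $u$ and $K_1u$ in \eqref{e.ib} gives
$\|A_1(x;u,v)\|_{i,q}\le C\alpha_1(u,v)$ for $u\ge2^J$ and all ends $i$ of
blocks. The case $i=N$ and Jensen's inequality give (ii). Finally, (iii) follows
from \eqref{e.drift} and Lemma~\ref{l.sum} with $\Xi=C\alpha_1(L,R)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.ent}}

Sample $\xi$ from $\Q$ bit by bit. The expected total cost of layer $j$ is
$h_j$. We define a second control $\xi'$ along with it. Let $\xi'_i=\xi_i$,
unless the costs of $\xi$ up to and including $c_i$ violate \eqref{e.quota} for
the current layer and some dyadic square containing the current site. In that
case, let $\xi_i'$ be a fresh sample from the $\P$-law of the bit. This decision
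is predictable, so $\xi'$ is tame in the joint filtration. Using the same final
noise, we obtain configurations $\omega$ and $\omega'$.

Call a dyadic square $D$ of side $u$ {\bf heavy} if $c_j(D)>\kappa_j(u)$ under
$\xi$ for some $j\le J$ with $2^j\le u$. Whether $D$ is heavy is known at the
end $i(u)$ of layer $J\wedge\log_2u$. The two configurations agree off the heavy
squares. The expected number $n(u)$ of heavy squares of side $u$ satisfies
\begin{equation}\label{e.heavy}
n(u)\le\sum_j\frac{h_j}{\kappa_j(u)}=
\begin{cases}W\,(L/u)^{3/5},&u\le L,\\W\,(L/u)^{2/5},&u\ge L.\end{cases}
\end{equation}

Suppose that $A_1(0;r',R')$ holds in $\omega$ but not in $\omega'$. Consider the
outermost closed circuit of $\omega'$ in this annulus. Each of its sites is in
the outer layer or is adjacent to an open path leading there. The circuit meets
the open arm of $\omega$, necessarily in a heavy square $D$. Let $u$ be the side
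of $D$, fix $y_D\in D\cap\Lambda_R$, and set
\[
\rho_D:=\max(|y_D|,L,100u),\qquad
d:=\min\bigl(\rho_D/100,\ \bigl||y_D|-R'\bigr|/2\bigr).
\]
Then $\omega'$ belongs to $A_3(y_D;u,d)\cap A_1(0;2\rho_D,R/2)$. Let $g_D$ be
the average of this event over $R'$. We have shown that
\begin{equation}\label{e.witness}
f(\omega)\le f(\omega')+\sum_{D\text{ heavy}}g_D(\omega').
\end{equation}
The average of $1\wedge(u/d)^{13/20}$ over $R'$ is at most
$C(u/\rho_D)^{13/20}$. So Lemmas~\ref{l.prod} and~\ref{l.tame} and
\eqref{e.arms} give
\[
\|g_D\|^*_{i(u)}\le C(u/\rho_D)^{13/20}(\rho_D/L)^{1/9}\alpha_1(L,R).
\]
At most $C(\rho/u)^2$ squares of side $u$ have $\rho_D\in[\rho,2\rho)$.
Condition on $\F_{i(u)}$ and apply H\"older's inequality jointly in $D$ and the
randomness. The expected contribution of these squares to \eqref{e.witness} is
at most
\[
C\,n(u)^{0.99}\,(\rho/u)^{0.02}\,(u/\rho)^{0.65}\,(\rho/L)^{1/9}\,\alpha_1(L,R).
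\]
Sum over dyadic $\rho\ge(u\vee L)/2$ and use \eqref{e.heavy}. The result is at
most $CW^{0.99}\alpha_1(L,R)$ times $(u/L)^{0.03}$ for $u\le L$, and times
$(L/u)^{1/4}$ for $u\ge L$. This is summable over dyadic $u$. The first term of
\eqref{e.witness} is bounded by Lemma~\ref{l.tame}(iii). \qed

\subsection{Time averages}

For $t\le1$ and $n\ge1$, set
\[
\ell:=\ell(t),\quad L:=n^2\ell,\quad J:=\lfloor\log_2L\rfloor,\quad
\tau:=2^{-3J/4}\asymp t\,n^{-3/2},\quad m:=\lceil t/\tau\rceil.
\]
A late layer occupies a short time interval. It therefore cannot receive much
entropy for many target times at once. This is the point of the next lemma.

\begin{lemma}\label{l.avg}
Let $R\ge2L$, $f=f_1(0;L,R)$, $u\in[\tau,2\tau]$ and
$Z:=m^{-1}\sum_{i=1}^mP_uf(\omega_{i\tau})$. For every $\lambda_0>0$ there is
$c(\lambda_0)>0$ such that
\[
\P\bigl[Z\ge\E f+\lambda\,\alpha_1(L,R)\bigr]\le e^{-c(\lambda_0)\lambda n}
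\qquad(\lambda\ge\lambda_0).
\]
In particular, $\|Z\|_n\le C\alpha_1(L,R)$.
\end{lemma}

\begin{proof}
Let $e^{-h}>0$ be the probability of the event, and let $\Q$ be the law of the
process conditioned on it. Let $h(s)$ be the relative entropy of $\Q$ restricted
to the past up to time $s$. This function is nondecreasing and takes values in
$[0,h]$.

For each $i$, apply Proposition~\ref{p.ent} with $\tau_J=u$, with the origin of
time moved to $s_i:=i\tau+u$, and with the law that $\Q$ induces on the layers.
The left side of the proposition is $\E_\Q P_uf(\omega_{i\tau})$. The entropies
satisfy $h_j^{(i)}\le h$. Under $\P$, layer $j\ge1$ is independent of the whole
past before time $s_i-\tau_{j-1}$. So convexity and the chain rule give
$h_j^{(i)}\le h(s_i-\tau_j)-h(s_i-\tau_{j-1})$. As $i$ varies, these time
intervals cover each point at most $2\tau_j/\tau$ times. Hence
\[
\frac1m\sum_ih_j^{(i)}\le4h\min\bigl(1,(\ell/2^j)^{3/4}\bigr).
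\]
Take $\eta_j=c\,\eta\min(2^j/\ell,\ell/2^j)^{1/16}$. The average of $W$ over $i$
is then at most $C\eta^{-2}h(\ell/L)^{1/2}=C\eta^{-2}h/n$. By concavity,
$\lambda\le C\eta+C(\eta^{-2}h/n)^{0.99}$. It remains to choose
$\eta\le\eta_*$ with $C\eta\le\lambda_0/2$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t.persist}]
We may assume that $T$ is large. A crossing implies $f:=f_1(x;r,2r)=1$, where
$x$ is the midpoint of the left side. By RSW, $\E f\le1-2c_0$ for some $c_0>0$.
Take $t=Tr^{-3/4}$ and $n=T^{2/3}$, so that $L=r$ and $m\asymp T$. By
Lemma~\ref{l.avg} and stationarity, the average of
$P_\tau f(\omega_{(i-1)\tau})$ over $0\le i<m$ is at most $1-c_0$, except with
probability $e^{-cn}$. The variables
$f(\omega_{i\tau})-P_\tau f(\omega_{(i-1)\tau})$ are bounded martingale
differences. By Azuma's inequality, their average is less than $c_0$, except
with probability $e^{-cm}$. Outside these two events, $f(\omega_{i\tau})<1$ for
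some $i\tau\in[0,t]$.
\end{proof}

\begin{proposition}\label{p.mom}
There is $n_0$ such that for all integers $n\ge n_0$ and all $t\le1$,
\[
\E\bigl[\mu[0,t]^n\bigr]\le\alpha(\ell(t))\,
\bigl(C\,t/\alpha(n^2\ell(t))\bigr)^n.
\]
\end{proposition}

\begin{proof}
We use a Rosenthal-type inequality. If $Y_i\ge0$ are adapted and $a_i$ is the
conditional mean of $Y_i$ given the past, then
\begin{equation}\label{e.ros}
\Bigl\|\sum Y_i\Bigr\|_n\le3\Bigl\|\sum a_i\Bigr\|_n
+n\Bigl(\sum\|Y_i\|_n^n\Bigr)^{1/n}.
\end{equation}
To see this, note that $(x+y)^n\le x^n+3nx^{n-1}y+(ny)^n$ for $x,y\ge0$, by
separating the cases $(n-1)y\le x$ and $(n-1)y>x$. Let
$D_i:=\sum_{l\le i}(Y_l-3a_l)$, and take $x=(D_{i-1}-3a_i)_+$ and $y=Y_i$. We
get $\E(D_i)_+^n\le\E(D_{i-1})_+^n+n^n\E Y_i^n$, which implies \eqref{e.ros}.

Fix $n\ge2$ and $R$, and set
\[
\beta(t):=\Bigl\|\int_0^tA_1(0;n^2\ell(t),R)(\omega_s)\,ds\Bigr\|_n,\qquad
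\psi(t):=t\,\alpha_1(n^2\ell(t),R).
\]
If $R<2L$, then $\beta(t)\le t\le C\psi(t)$. Otherwise, for $1\le i\le m$, let
$Y_i$ be the integral of $A_1(0;L,R)(\omega_s)$ over $[(i+1)\tau,(i+2)\tau]$.
Then $\|Y_i\|_n\le\beta(\tau)$, because $\tau\le t$. The conditional mean of
$Y_i$ given the past up to time $i\tau$ is at most
$\int_\tau^{2\tau}P_uf(\omega_{i\tau})\,du$. Apply \eqref{e.ros} separately to
even and odd $i$. Since $m^{1/n}\le C$, Lemma~\ref{l.avg} gives
\[
\beta(t)\le C\psi(t)+Cn\,\beta(\tau).
\]
By \eqref{e.arms}, $\psi(\tau)\le C(\tau/t)^{23/27}\psi(t)\le
Cn^{-23/18}\psi(t)$. The number $\sigma:=\sup_{t\le1}\beta(t)/\psi(t)$ is
finite, and we have shown that $\sigma\le C+Cn^{-5/18}\sigma$. So $\sigma\le C$
for $n\ge n_0$.

The integral in \eqref{e.weak} vanishes unless $0\lra\ell$ at some time in
$[0,t]$. This event has probability at most $C\alpha(\ell)$ by (K3), and it is
independent of the process off $\Lambda_L$. So for $R\ge L$ the left side of
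\eqref{e.weak} satisfies the claimed bound, and the bound passes to the weak
limit.
\end{proof}

In particular, $\mu$ has no atoms.

\section{Producing a large local time}\label{s.low}

Let $\G(r)$ be the event that there are open circuits around the origin in
$\Lambda_{2r}\setminus\Lambda_r$ and in $\Lambda_{4r}\setminus\Lambda_{2r}$, and
an open arm from radius $r$ to radius $4r$. If $\G(r)$ holds for consecutive
dyadic values of $r$, then all of these circuits are connected. If $\G(r)$
fails, then $\Lambda_{4r}$ contains a closed path of diameter at least $r-2$.

\begin{lemma}\label{l.cheap}
There is $m_0$ with the following property. Let $t\le1$, $r\ge\ell:=\ell(t)$ and
$m\ge m_0$. With probability at least $\exp(-Cm^{3/2}(r/\ell)^{1/2})$, the set
of times in $[0,t]$ at which $\G(r)$ fails has measure at most $e^{-cm}t$. If
$m\ge m_0(1+\log(r/\ell))$, the same bound holds for the probability that this
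set is empty.
\end{lemma}

Raising the density of open sites would cost too much entropy. We imitate its
effect on connectivity by a cheaper change.

\begin{proof}
Set $r_0:=r/m$. Large constants $\lambda,K,K'$ are chosen below, in this order.
If $r_0\le K'\ell$, then (K3) and the Harris inequality show that $\G(r)$ holds
throughout $[0,t]$ with probability at least $e^{-Cr/\ell}\ge e^{-CK'm}$. So
assume that $r_0>K'\ell$.

Let $b:=\lceil\ell\rceil$ and tile the plane by squares $T=\Lambda(z,(K+2)b)$.
Set $T':=\Lambda(z,(K+1)b)$. Call $\Lambda(z,Kb)$ the core of $T$, and
$T\setminus T'$ its frame. Let $\zeta$ contain each site of each core
independently with probability $\sigma:=\lambda r_0^{-3/4}$. For large $K'$ we
have $\sigma\le t$, and the tiles have diameter at most $r_0/100$. Write
$\omega_s\vee\zeta$ for $\omega_s$ with the sites of $\zeta$ opened. Counting
flips gives, for any local function $g$,
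\begin{equation}\label{e.flips}
\E\sup_{s\le t'}g(\omega_s\vee\zeta)\le\E g(\omega_0\vee\zeta)
+t'\sum_y\E\nabla_{\{y\}}g(\omega_0\vee\zeta).
\end{equation}

\medskip\noindent{\bf Step 1}: the process $\omega_s\vee\zeta$.
Let $g$ be $f_1(x;r_0,4r_0)$ with the colors exchanged, and let $\eps_0$ be a
small absolute constant. By (K2), choose $\lambda$ so that $g$ would have mean
at most $\eps_0$ if $\zeta$ had density $\sigma$ everywhere. The sites outside
the cores have density $O(1/K)$. By Corollary~\ref{c.piv}(iii), removing them
from $\zeta$ one at a time changes the mean by at most
$\sigma\cdot C_\lambda r_0^{-5/4}\cdot r_0^2/K$. This is at most $\eps_0$ for
large $K$. By \eqref{e.flips}, the probability of a closed arm in the annulus
$(x;r_0,4r_0)$ at some time in an interval of length $c\,r_0^{-3/4}$ is then at
most $3\eps_0$.

These events are independent for centers more than $8r_0$ apart. Peierls'
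argument shows that, in such an interval, a closed path of diameter $r/2$ meets
$\Lambda_{5r}$ with probability at most $Cm^2e^{-cm}$. We can divide $[0,t]$
into at most $C(r/\ell)^{3/4}$ such intervals. So for large $m_0$, with
probability at least $1/2$, the set of times at which there is such a path has
measure at most $e^{-cm}t$, or is empty under the stronger hypothesis on $m$.

\medskip\noindent{\bf Step 2}: the imitation.
Call a tile $T$ active if, at some time $s\in[0,t]$, two sites in the outer
layer of $T'$ are joined by a closed path in $T'$ in $\omega_s$ but not in
$\omega_s\vee\zeta$. Let $O_T$ be the event that the frame contains a circuit
around $T'$ which is open throughout $[0,t]$. By (K3), $\P[O_T]\ge c$. In each
active tile that meets $\Lambda_{4r}$, replace the process in the frame by a
larger one with law $\P[\,\cdot\mid O_T]$. This is possible by the Harris
inequality and Strassen's theorem. Call the result $\tilde\omega$, and its law
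$\Q$.

A long closed path of $\tilde\omega_s$ in $\Lambda_{4r}$ is closed in
$\omega_s$, and it cannot enter $T'$ when $T$ is active. Its passages through
the other squares $T'$ can be replaced by paths that are closed in
$\omega_s\vee\zeta$. So if $\G(r)$ fails in $\tilde\omega_s$, there is a path as
in Step 1. The event of the lemma thus has $\Q$-probability at least $1/2$.

\medskip\noindent{\bf Step 3}: the entropy.
Let $p_T$ be the conditional probability that $T$ is active given the process
$\omega$ in $T'$. Under $\Q$ the tiles are independent, and a modified tile has
density $1+p_T(1_{O_T}/\P[O_T]-1)$. Its relative entropy is at most the variance
of this density, hence at most $C\,\E p_T^2$.

Open the sites of $\zeta$ one at a time in a fixed order. If $T$ is active, then
for some $v\in\zeta$ in its core, $A_4(v;1,b)$ holds at some time in
$\omega_s\vee\zeta^{<v}$, where $\zeta^{<v}$ is the part of $\zeta$ preceding
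$v$. By \eqref{e.flips}, (K1) and Corollary~\ref{c.piv}(iii), for $u\le u'\le b$
the event $A_4(v;u,u')$ occurs in this process during $[0,t]$ with probability
at most $C(u/u')^{5/4}$. Now expand $p_T^2$ using two independent copies of
$\zeta$. For sites $v,v'$ with $d:=|v-v'|\vee1$, use the annuli with radii $1$
and $(d/3)\wedge b$ around both sites, and the annulus $(v;2d,b)$. These are
disjoint, so
\[
\E p_T^2\le C\sigma^2\sum_{v,v'}(d\wedge b)^{-5/4}b^{-5/4}\le C\sigma^2b^{3/2}.
\]
The total relative entropy $h$ of $\Q$ is therefore at most
$C(r/b)^2\sigma^2b^{3/2}\le Cm^{3/2}(r/\ell)^{1/2}$. An event of
$\Q$-probability at least $1/2$ has $\P$-probability at least $e^{-2h}/4$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t.persist}]
The event $\G(2r)$ implies a left-right crossing of a fixed translate of
$\Lambda_r$. Apply Lemma~\ref{l.cheap} with $t=Tr^{-3/4}$ and $m=C\log T$.
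\end{proof}

\begin{lemma}\label{l.boost}
There are constants $c_1,C_1,n_1$ with the following property. For $t\le1$,
$\ell=\ell(t)$ and $n\ge n_1$, there is an increasing event $E=E(t,n)$ with
$\P[E]\ge e^{-C_1n}$, depending only on the sites of
$\Lambda_{4n^2\ell}\setminus\Lambda_{\ell/(2n)}$, such that
$\mathcal S:=\{\mu[0,t]<c_1t/\alpha(n^2\ell)\}$ satisfies:
\begin{enumerate}
\item[(i)] $\P[\mathcal S^c]\ge c\,\alpha(\ell)\,\P[E]$;
\item[(ii)] if $\ell\ge n$ and $\ell(\delta)\ge8n^2\ell$, then
$\P\bigl[\Exc\cap[0,\delta]\ne\emptyset,\ E,\ \mathcal S\bigr]
\le Cn^{-5/12}\alpha(\ell(\delta))\,\P[E]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ and $L$ be the largest powers of $2$ not exceeding $(\ell/n)\vee1$ and
$n^2\ell$. For large $R$, put $f:=f_1(0;L,R)$ and $f':=f_1(0;4L,R)\ge f$. Fix an
absolute $\eps>0$ with $\eps\,\E f'\le\E f/4$. Let $S$ be the set of times in
$[0,t]$ at which $\G(r)$ fails for some dyadic $r\in(\ell,L]$. Let $E$ be the
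event that $S$ has measure at most $\eps t$ and that $\G(r)$ holds throughout
$[0,t]$ for all dyadic $r\in[a,\ell]$. Apply Lemma~\ref{l.cheap} with
$m=C(1+\log(L/r))$, together with (K3) and the Harris inequality. This gives
$\log(1/\P[E])\le C\log n+C(L/\ell)^{1/2}\le C_1n$.

Let $I$ be the event that $E$ holds and that $0\lra2a$ throughout $[0,t]$. We
claim that every increasing event $O$ depending on the sites outside
$\Lambda_{4L}$ satisfies
\begin{equation}\label{e.IO}
\P[I\cap O\cap\mathcal S]\le C\,\P[I]\,\P[O]/n.
\end{equation}
Let $Y:=\int_{[0,t]\setminus S}f(\omega_s)\,ds/\E f$, which is increasing. Then
$(3t/4-Y)_+\le Y_1+Y_2$, where
\[
Y_1:=\Bigl(t-\int_0^t\frac{f(\omega_s)}{\E f}\,ds\Bigr)_+,\qquad
Y_2:=\Bigl(\int_S\frac{f'(\omega_s)}{\E f}\,ds-\frac t4\Bigr)_+.
\]
By the Harris inequality and Corollary~\ref{c.piv}(ii),
$\E[1_IY_1^2]\le C\P[I]t^2/n$. The same bound holds for $Y_2$, by conditioning
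on the process in $\Lambda_{4L}$, which determines $I$ and $S$ and is
independent of $f'$. The Harris inequality under this conditioning now gives
\[
\E\bigl[1_{I\cap O}(3t/4-Y)_+^2\bigr]\le C\,\P[I]\,\P[O]\,t^2/n.
\]
Let $X_R$ be the average of the left side of \eqref{e.weak} over radii
$R'\in[3R/4,R]$, with weights proportional to $\alpha(R')$. On $I$, at times
outside $S$, the origin is connected to an open circuit around $\Lambda_{2L}$.
So on $I$ we have $X_R\ge4c_1Y/\alpha(n^2\ell)$ for a suitable $c_1$. Since
$X_R\to\mu[0,t]$ weakly, and continuous convex functionals are weakly lower
semicontinuous, the last display remains true with
$\alpha(n^2\ell)\,\mu[0,t]/(4c_1)$ in place of $Y$. Markov's inequality gives
\eqref{e.IO}.

Part (i) follows by taking $O$ to be the sure event, as
$\P[I]\ge c\,\alpha(\ell)\P[E]$ by (K3).

For (ii), let $O$ be the event that $A_1(0;4L,\ell(\delta))$ holds at some time
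in $[0,\delta]$. By (K3) and \eqref{e.arms},
$\alpha(a)\P[O]\le Cn^{1/3}\alpha(\ell(\delta))$. Let $E'$ be $E$ without the
condition on $\G(a)$. It is independent of the process in $\Lambda_{2a}$, and
$\P[E']\le C\P[E]$. In particular, $\P[I]\le C\alpha(a)\P[E]$. If $\Exc$ meets
$[0,\delta]$ and $E$ holds, then $O$ holds, and either $I$ holds or the
indicator of $0\lra2a$ changes during $[0,t]$. By (K4), such a change has
probability at most $Cta^{3/4}\alpha(a)\le Cn^{-3/4}\alpha(a)$, and it is
independent of $E'\cap O$. With \eqref{e.IO}, the probability in (ii) is at most
$C(n^{-1}+n^{-3/4})\,\alpha(a)\,\P[E]\,\P[O]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.tail}]
Use \eqref{e.explicit}. The lower bound is Lemma~\ref{l.boost}(i) with
$n=C\lambda^{24/5}$. For large $\lambda$, the upper bound follows from
Proposition~\ref{p.mom} and Markov's inequality with
$n=\lfloor c\lambda^{24/5}\rfloor$. For bounded $\lambda$, it follows from
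$\E\mu[0,t]=t$.
\end{proof}

\section{Hausdorff measure of exceptional times}\label{s.haus}

By \eqref{e.explicit}, $\varphi(t)\asymp t/\alpha(n^2\ell(t))$ whenever
$n\asymp\log\log(1/t)$. Define the upper density
\[
D(s):=\limsup_{I\ni s,\ |I|\to0}\mu(I)/\varphi(|I|),
\]
where $I$ runs over closed intervals. The density theorem
(\cite{RT}, \cite[2.10.17--18]{Fed}) says that for every Borel set $B$ and
$\lambda\in(0,\infty)$,
\begin{equation}\label{e.RT}
D\le\lambda\text{ on }B\ \Rightarrow\ \mu(B)\le\lambda\Haus(B),\qquad
D\ge\lambda\text{ on }B\ \Rightarrow\ \mu(B)\ge\lambda\Haus(B).
\end{equation}
No constant is lost, because $\varphi$ is doubling and the intervals are not
required to be centered. We need three facts about $D$.

\begin{lemma}\label{l.upper}
A.s., $D\le C$ at $\mu$-almost every point.
\end{lemma}

\begin{proof}
Let $t=2^{-k}$ and $n=\lceil2\log k\rceil$, with $k$ large. Dividing $[0,1]$
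into intervals of length $t$, we get
\[
\E\,\mu\bigl\{s\in[0,1]:\mu[s-t,s+t]>\lambda\bigr\}
\le t^{-1}\lambda^{1-n}\,\E\bigl[\mu[0,3t]^n\bigr].
\]
If $\lambda$ is a large constant multiple of $\varphi(t)$, then
Proposition~\ref{p.mom} bounds this by
$Ce^{-n}\alpha(\ell(t))/\alpha(n^2\ell(t))\le Cn^{2/9}e^{-n}$. This is summable
in $k$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{lemma}\label{l.cover}
There is $c_2>0$ such that a.s.\ $\Haus\{s\in\Exc:D(s)<c_2\}=0$.
\end{lemma}

\begin{proof}
For small $\delta$, set $n:=\lfloor\log\log(1/\delta)/(2C_1)\rfloor$. Consider
those times $t_k:=\delta^{1/2}n^{-3k}$, $k\ge0$, which exceed $\delta^{3/4}$.
There are at least $c\log(1/\delta)/\log n$ of them. The events $E_k:=E(t_k,n)$
depend on disjoint annuli, and $\P[E_k]\ge(\log(1/\delta))^{-1/2}$. So we can
select a family of indices with $\log n\le\sum\P[E_k]\le1+\log n$. For an
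absolute $c_2>0$, we have $c_2\varphi(t_k)\le c_1t_k/\alpha(n^2\ell(t_k))$ for
all of them.

Call $[0,\delta]$ bad if it meets $\Exc$ and $\mu[0,t_k]<c_2\varphi(t_k)$ for
all selected $k$. By the Harris inequality and (K3), the probability that
$[0,\delta]$ meets $\Exc$ while no selected $E_k$ occurs is at most
$C\alpha(\ell(\delta))/n$. Adding Lemma~\ref{l.boost}(ii) over $k$ gives
\[
\P\bigl[[0,\delta]\text{ is bad}\bigr]\le C\alpha(\ell(\delta))\,n^{-5/12}\log n.
\]
Define bad intervals $[j\delta,(j+1)\delta]$ by shifting time. Since
$\varphi(\delta)\le Cn^{2/9}\delta/\alpha(\ell(\delta))$, the expected sum of
$\varphi(\delta)$ over the bad intervals meeting $[0,1]$ is at most
$Cn^{2/9-5/12}\log n$, which tends to $0$ with $\delta$.

Now fix $\eps>0$, and consider the points $s\in\Exc\cap[0,1]$ such that
$\mu(I)<c_2\varphi(|I|)$ for all $I\ni s$ with $|I|\le\eps$. For
$\delta\le\eps^2$ they are covered by bad intervals. By Fatou's lemma they form
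an $\Haus$-null set a.s. Let $\eps\to0$ along a sequence, and use stationarity.
\end{proof}

\begin{lemma}\label{l.01}
There is a constant $\lambda_*$ such that a.s.\ $D=\lambda_*$ at $\mu$-almost
every point.
\end{lemma}

\begin{proof}
Let $\P^*$ be the law of the dynamics run in both directions from the incipient
infinite cluster at time $0$. For bounded measurable $G$,
\begin{equation}\label{e.palm}
\E\int_0^1G(\omega_{s+\cdot})\,\mu(ds)=\E^*G.
\end{equation}
Indeed, if $G$ depends only on the sites of $\Lambda_r$, then both sides equal
$\E[G\,M_r(\omega_0)]$; compare \cite[Theorem 1.8]{HPS}. For every path
$\omega$, define $D_0(\omega)$ by the formula for $D(0)$, using intervals with
rational endpoints and $\liminf_r\int_IM_r(\omega_s)\,ds$ in place of $\mu(I)$.
Since $\mu$ has no atoms, $\P$-a.s.\ $D(s)=D_0(\omega_{s+\cdot})$ for all $s$.
By \eqref{e.palm}, it suffices to show that $D_0$ is $\P^*$-a.s.\ constant.

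Fix $r$. Under $\P^*$, a.s.\ the origin is connected at time $0$ to an open
circuit around $\Lambda_r$. For $s$ near $0$, nothing changes on or inside this
circuit. For such $s$ and all large $r'$, opening all of $\Lambda_r$ does not
alter $M_{r'}(\omega_s)$. So $D_0$ is a.s.\ equal to a function of the process
outside $\Lambda_r$.

It remains to see that $\P^*$ has a trivial spatial tail. This goes back to
\cite{KIIC}; we recall a short coupling proof, as in \cite{Cam}. Let $r<R<R'$,
and condition static percolation on $0\lra R'$ and on one of two admissible
configurations outside $\Lambda_R$. Under either law, any site of $\Lambda_R$ is
open with probability at least $1/2$ given the sites revealed so far, by the
Harris inequality. So we can sample both, site by site, above a common critical
configuration. Explore in this way the closed clusters of that configuration
which touch the boundary of $\Lambda_R$. Except with probability
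$\alpha_1(r+1,R)$, we find a circuit around $\Lambda_r$ that is open in all
three configurations and has an unexplored interior. Inside it, the two
conditional laws coincide. Let $R'\to\infty$, and recall that given $\omega_0$
the sites evolve independently. It follows that under $\P^*$ the covariance of
an event in $\Lambda_r$ and an event outside $\Lambda_R$ is at most
$\alpha_1(r+1,R)$ in absolute value. This tends to $0$ as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By Lemma~\ref{l.upper}, $\lambda_*<\infty$. By Lemma~\ref{l.cover} and
\eqref{e.RT}, the set $\{D<c_2\}$ is $\mu$-null. Since $\E\mu[0,1]=1$, it
follows that $\lambda_*\ge c_2$. On $\Exc\cap\{D=\lambda_*\}$, which carries
$\mu$, \eqref{e.RT} gives $\mu=\lambda_*\Haus$. The rest of $\Exc$ is
$\Haus$-null: its part in $\{D<c_2\}$ by Lemma~\ref{l.cover}, and its part in
$\{D\ge c_2\}$ by \eqref{e.RT}, being $\mu$-null. This proves the identity, with
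$a_*=1/\lambda_*$.

The set of times in $[0,1]$ with an infinite cluster is a countable union of
sets distributed as $\Exc\cap[0,1]$, so its measure is $\sigma$-finite. The
measure is positive with positive probability, and hence a.s., by ergodicity
under translations of the lattice.
\end{proof}

\section{Some open questions}\label{s.open}

\begin{enumerate}
\item Can the logarithmic factor in Theorem~\ref{t.persist} be removed?
\item Is $\mu$ a multiple of the $31/36$-dimensional Minkowski content of
$\Exc$? This is the other half of \cite[Question 2.7]{HPS}.
\item What are the exact gauges for the two-arm and three-arm exceptional times
of~\cite{TV}? Our use of monotonicity in Sections~\ref{s.low} and~\ref{s.haus}
does not extend to them.
\item Does Theorem~\ref{t.main} hold for bond percolation on the square lattice?
Our proof uses the values of the arm exponents.
\end{enumerate}

\appendix
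\section{Appendix: The one-arm probability}

Here we prove Theorem~\ref{t.onearm}. We show that the eigenfunction found
in~\cite{LSW} gives a martingale for the discrete radial exploration, up to
errors that are summable over scales. The moments of the driving function are
read off from an observable, as in~\cite{LERW}. For this we need a power rate in
Cardy's formula. Such rates were proved in~\cite{MNW,BCL}. We need one that is
uniform over all domains, so we include a proof.

Represent sites by hexagons, in the usual Euclidean embedding. A {\bf domain}
$\Omega$ is a simply connected finite union of hexagons containing the origin.
Let $\phi$ map the unit disk conformally onto $\Omega$, with $\phi(0)=0$ and
$\rho:=\phi'(0)>0$. We assume that $\rho$ is large. The {\bf angle} of a
boundary point is the argument of its preimage. By Beurling's estimate, the
preimage of each hexagon of $\Omega$ has diameter $O(\rho^{-1/2})$.

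\begin{lemma}\label{l.rsw}
Let $|w_0|\le1$ and $\delta\ge\rho^{-1/2}$. The probability that some open path
in $\Omega$ has a preimage which joins $\{|w-w_0|\le\delta\}$ to
$\{|w-w_0|\ge1/100\}$ is at most $C\delta^c$.
\end{lemma}

\begin{proof}
For each $r\le1/200$ there are $z$ and $d$ such that the image of every curve
crossing the ring $\{r\le|w-w_0|\le2r\}$ has diameter at least $cd$ and comes
within $Cd$ of $z$. If $r<(1-|w_0|)/10$, this is Koebe's theorem. Otherwise,
take $z=\phi((1-r)w_0)$ and $d=\operatorname{dist}(z,\p\Omega)$. Brownian motion
from $z$ hits such a curve before $\p\Omega$ with probability at least $c$, and
the claim follows from the estimates of Koebe and Beurling. By RSW and the
Harris inequality, with probability at least $c$ no open path has these two
properties. So each ring is crossed with probability at most $1-c$. The rings
with $r=8^{-j}\ge C\delta$ meet disjoint sets of hexagons, and we multiply over
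them.
\end{proof}

\begin{lemma}\label{l.cardy}
If four boundary vertices of $\Omega$ have angles at least $1/10$ apart, then
the associated crossing probability differs from Cardy's formula by at most
$C\rho^{-c}$.
\end{lemma}

\begin{proof}
Let $a_1,a_2,a_3$ be three of the vertices, in counterclockwise order, and put
$\tau=e^{2\pi i/3}$. For a vertex $z$ of the hexagonal lattice, let $E_j(z)$ be
the event that an open simple path joins the two arcs meeting at $a_j$ and
separates $z$ from the third arc. Set $U_j(z):=\P[E_j(z)]$. For an edge
$e=(z,z')$, which we also view as the vector $z'-z$, set
$h_j(e):=\P[E_j(z')\setminus E_j(z)]$. We use two combinatorial facts from
Smirnov's proof~\cite{Smi}; see also \cite[Chapter 7]{BR}. First, if exactly one
of $E_j(z),E_j(z')$ holds, then any connected set of hexagons containing $z$ and
$z'$ is joined to each of the three arcs by a monochromatic path. Second,
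$h_{j+1}(\tau e)=h_j(e)$, where an interior edge is rotated about its initial
vertex.

Transport the $U_j$ conformally to the triangle $\Delta$ with vertices $\tau^j$,
extending them to be piecewise constant. By the first fact and
Lemma~\ref{l.rsw}, we have $h_j\le C\rho^{-c}$ and
\begin{equation}\label{e.holder}
|U_j(w)-U_j(w')|\le C(|w-w'|+\rho^{-1/2})^c\qquad(w,w'\in\Delta).
\end{equation}
For the same reason, up to errors $O(\rho^{-c})$, the function $U_j$ is $1$ at
$a_j$ and $0$ on the opposite side, and the crossing probability is the value of
one of the $U_j$ at the fourth vertex. We must show that the $U_j$ are close to
the barycentric coordinates.

For $\lambda\in\{1,\tau\}$, put $G_\lambda:=\sum\lambda^jU_j$ and
$h:=\sum\lambda^jh_j$. Then $G_\lambda(z')-G_\lambda(z)=h(z,z')-h(z',z)$. By the
second fact, $\sum e\,h(e)=0$ over the three edges leaving a vertex. Let $\chi$
be smooth and supported away from $\p\Omega$, and consider
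\[
\sum_{e=(z,z')}\chi\Bigl(\frac{z+z'}2\Bigr)\,e\,
\bigl(G_\lambda(z')-G_\lambda(z)\bigr)
=2\sum_{e=(z,z')}\chi\Bigl(\frac{z+z'}2\Bigr)\,e\,h(e).
\]
Sum by parts on the left, and group the edges by $z$ on the right. This gives
\begin{equation}\label{e.dbar}
\Bigl|\int G_\lambda\,\bar\p\chi\Bigr|\le C\,n_\chi\,
\bigl(\rho^{-c}\|\nabla\chi\|_\infty+\|\nabla^2\chi\|_\infty\bigr),
\end{equation}
where $n_\chi$ is the number of hexagons meeting the support of $\chi$. Now
mollify $G_\lambda$ in $\Delta$ at a scale $\delta\ge\rho^{-1/2}$. Under the
conformal map $\Psi:\Omega\to\Delta$, a test function $\chi_0$ for $\bar\p$
pulls back to $\chi=(\chi_0\circ\Psi)\Psi'$. By Koebe's theorem, at distance
$\delta$ from $\p\Delta$ the map $\Psi$ is scaling by $1/\rho$ up to distortions
$\delta^{-C}$. So \eqref{e.dbar} shows that $\bar\p$ of the mollified function
is $O(\delta^{-C}\rho^{-c})$ at distance more than $2\delta$ from $\p\Delta$.
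Take $\delta$ to be a small negative power of $\rho$, so that this bound is at
most $\delta$.

Since $G_1$ is real, the mollified $G_1$ has a small gradient. By
\eqref{e.holder} and the value at a corner, $G_1=1+O(\delta^c)$. Consequently,
the vector field $G_\tau(w)-w$ is tangent to the sides of $\Delta$, up to
$O(\delta^c)$. Extend it to a vector field on the plane that is invariant under
reflections in the sides. The extension is doubly periodic and has mean zero, by
its rotational symmetry. Mollify it at scale $\delta$. Its $\bar\p$ derivative
is $O(\delta^{c-1})$ within $2\delta$ of the reflecting lines, by
\eqref{e.holder}, and is $O(\delta)$ elsewhere. The Cauchy kernel of the torus
is $O(1/|w|)$, so the mollified field is $O(\delta^c\log(1/\delta))$. By
\eqref{e.holder}, so is $G_\tau(w)-w$. As $G_1$ and $G_\tau$ determine the $U_j$
linearly, the lemma follows.
\end{proof}

We now describe the exploration. A state consists of a domain $\Omega$ and a
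nonempty counterclockwise boundary arc $A$, possibly the whole boundary, whose
terminal vertex is called the {\bf tip}. Let $u$ be the probability that an open
path in $\Omega$ joins the origin to a hexagon with an edge in $A$. In one
{\bf move}, we reveal the hexagon $H$ of $\Omega$ containing the last edge of
$A$, and pass to the component $\tilde\Omega$ of the origin in
$\Omega\setminus H$. Its boundary consists of an arc $J\subset\p\Omega$ followed
by an arc $I\subset\p H$. If $H$ is open, the new arc is $(A\cap J)\cup I$, and
the new tip is the end of $I$. If $H$ is closed, they are $A\cap J$ and the end
of $J$. Clearly $u$ is a martingale. The motion of the domain and the tip does
not depend on where $A$ begins.

The removed set has a preimage of diameter $O(\rho^{-1/2})$. So a move changes
$\log\rho$ and the angle of the tip by $O(\rho^{-1/2})$, and only boundary
points within that angle of the tip are lost. Apply the Herglotz formula to
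$\log(\phi^{-1}(\tilde\phi(w))/w)$. It shows that the old and new angles of a
point of $J$ are related by
\begin{equation}\label{e.herg}
\tilde x=x+\int\cot\frac{\tilde x-v}2\,\nu(dv),
\end{equation}
where $\nu$ is a positive measure of mass $\log(\rho/\tilde\rho)$ on the new
angles of $I$.

Fix a small absolute $\gamma>0$, and let $\eps\asymp\rho^{-\gamma}$. A
{\bf step} consists of moves made until $s+W^2\ge\eps^2$, where $s$ is the
decrease of $\log\rho$ and $W$ is the increment of the angle of the tip. Thus
$s=O(\eps^2)$ and $|W|\le2\eps$. Consider a boundary point whose angle, measured
from the tip, is $x\in[10\eps,2\pi-10\eps]$. By \eqref{e.herg}, it is pushed
away from the tip, it survives the step, and this relative angle becomes
\begin{equation}\label{e.step}
x+s\cot(x/2)-W+O\bigl(\eps^3/\min(x,2\pi-x)^2\bigr).
\end{equation}

\begin{lemma}\label{l.moments}
From any state, one step satisfies $\E W=O(\eps^3)$ and
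$\E[W^2-6s]=O(\eps^3)$. Consequently, $\E s\asymp\E W^2\asymp\eps^2$.
\end{lemma}

\begin{proof}
Let $w$ be the angle of the tip, and choose well-separated boundary vertices
with angles $w<x_1<x_2<x_3<w+2\pi$. We may let $A$ begin at $x_3$. The
probability of an open crossing from $A$ to the arc $[x_1,x_2]$ is then a
martingale during the step. By Lemma~\ref{l.cardy}, for small $\gamma$ it is
within $O(\eps^3)$ of Cardy's function $U(w,x_1,x_2,x_3)$. By the
Schwarz--Christoffel formula, $\p_wU$ is a nonzero multiple of
$\prod_j\sin((x_j-w)/2)^{-2/3}$. With $b_j:=\cot((x_j-w)/2)$, this gives
$3\,\p_w^2U=(\sum b_j)\,\p_wU$. The M\"obius vector field on the circle that
takes the values $b_j$ at $x_j$ takes the value $\sum b_j$ at $w$. So M\"obius
invariance gives $\sum b_j\p_{x_j}U=-3\,\p_w^2U$. Taylor's formula and
\eqref{e.step} now yield
\[
\E W+\tfrac16(b_1+b_2+b_3)\,\E[W^2-6s]=O(\eps^3).
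\]
Use two choices of the vertices for which the values of $\sum b_j$ differ by at
least $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.onearm}]
Let $y$ be the angle from the tip to the initial point of $A$, so that $A$ has
angular length $2\pi-y$. Set
\[
h(y):=\cos(y/4)^{1/3},\qquad\Phi:=\rho^{-5/48}h(y).
\]
A direct computation gives
\begin{equation}\label{e.ode}
3h''+\cot(y/2)\,h'+\tfrac5{48}\,h=0.
\end{equation}
By Lemma~\ref{l.rsw} and independence from a disk of radius $c\rho$ about the
origin,
\begin{equation}\label{e.usmall}
u\le C(2\pi-y+\rho^{-1/2})^c\,\alpha(\rho).
\end{equation}

Start from the hexagons of $\Lambda_R$, with $A$ the whole boundary. Then $y=0$,
$u=\alpha(R)$ and $\Phi\asymp R^{-5/48}$. We run stages
$k=\lceil\log\rho\rceil,\lceil\log\rho\rceil-1,\dots$, down to a large constant
$k_0$. In stage $k$, let $\eps=e^{-\gamma k}$ and $\delta=\eps^{1/10}$, and make
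steps until $\rho\le e^{k-1}$. If $y>2\pi-\delta$ before some step, kill the
process and set $u=\Phi=0$. Let $p_k$ be the probability of being alive at the
start of stage $k$, and let $u_k$ and $\Phi_k$ be the means of $u$ and $\Phi$ at
that moment. Every revealed hexagon touches the original boundary or an open
path leading to it. Since $\operatorname{dist}(0,\p\Omega)\le\rho$, it follows
that
\begin{equation}\label{e.pk}
p_k\le C\alpha(R)/\alpha(e^k).
\end{equation}

By \eqref{e.usmall} and \eqref{e.pk}, killing in stage $k$ lowers the mean of
$u$ by at most $Ce^{-ck}\alpha(R)$. So $u_k\ge\alpha(R)/2$ for $k\ge k_0$. Using
\eqref{e.usmall} and \eqref{e.pk} again, at least half of $u_k$ comes from
states with $2\pi-y\ge c$. These states thus have probability at least
$c\,\alpha(R)/\alpha(e^k)$, and so
\begin{equation}\label{e.Phik}
\Phi_k\asymp e^{-5k/48}\alpha(R)/\alpha(e^k).
\end{equation}

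Next, we bound the change in the mean of $\Phi$ during stage $k$, started from a
living state. By Lemma~\ref{l.moments}, the expected number of steps is
$O(\eps^{-2})$. Write $\tilde y$ for the value of $y$ after a step. If
$\delta\le y\le2\pi-\delta$, then \eqref{e.step}, \eqref{e.ode} and
Lemma~\ref{l.moments} give
\[
\E\bigl[e^{5s/48}h(\tilde y)\bigr]-h(y)=O(\eps^3\delta^{-3}).
\]
If $y<\delta$, the left side is $O(\eps^2)$, because $h'(y)=O(y)$. Indeed, for
$y\ge10\eps$, \eqref{e.step} gives $\tilde y-y=O(\eps)$ and
$\E[\tilde y-y]=O(\eps^2/y)$. For $y<10\eps$, comparison with the point at angle
$10\eps$ gives $\tilde y=O(\eps)$.

There are few steps with $y<\delta$. To see this, note that $\tilde y\ge y-W$
whenever $y\le1$. This is because the initial point of $A$, when lost, is
replaced by a point of larger angle, and \eqref{e.herg} can only increase that
angle. Choose a nondecreasing $C^2$ function $\psi$ on $[-\delta,\infty)$,
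constant on $[1/2,\infty)$, with $|\psi|+|\psi'|\le C$, with $\psi''\ge-C$
everywhere, and with $\psi''\ge1/\delta$ on $[-\delta,2\delta]$.
Lemma~\ref{l.moments} gives
\[
\E\psi(\tilde y)-\psi(y)\ge c\,\eps^2\delta^{-1}1_{\{y<\delta\}}-C\eps^2.
\]
Summing over the stage shows that the expected number of steps with $y<\delta$
is $O(\delta\eps^{-2})$.

Finally, $h\le\delta^{1/3}$ when the process is killed. Altogether,
\[
|\Phi_{k-1}-\Phi_k|\le
C\bigl(\eps\delta^{-3}+\delta+\delta^{1/3}\bigr)e^{-5k/48}p_k
\le Ce^{-ck}\Phi_k,
\]
by \eqref{e.pk} and \eqref{e.Phik}. For large $k_0$, the product of the factors
$1\pm Ce^{-ck}$ is bounded away from $0$ and $\infty$, so
$\Phi_{k_0}\asymp R^{-5/48}$. On the other hand, $\Phi_{k_0}\asymp\alpha(R)$ by
\eqref{e.Phik}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BCL} I. Binder, L. Chayes and H. K. Lei, On the rate of convergence for
critical crossing probabilities, arXiv:1210.1917.
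\bibitem{BR} B. Bollob\'as and O. Riordan, {\em Percolation}, Cambridge
University Press, 2006.
\bibitem{Cam} F. Camia, Conformal covariance of connection probabilities and
fields in 2D critical percolation, {\em Comm. Pure Appl. Math.} 77 (2024).
\bibitem{DGLZ} H. Du, Y. Gao, X. Li and Z. Zhuang, Sharp asymptotics for arm
probabilities in critical planar percolation, {\em Comm. Math. Phys.} 405
(2024); arXiv:2205.15901.
\bibitem{Fed} H. Federer, {\em Geometric Measure Theory}, Springer, 1969.
\bibitem{GPS} C. Garban, G. Pete and O. Schramm, The Fourier spectrum of
critical percolation, {\em Acta Math.} 205 (2010).
\bibitem{HaPS} O. H\"aggstr\"om, Y. Peres and J. E. Steif, Dynamical
percolation, {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).
\bibitem{HMP} A. Hammond, E. Mossel and G. Pete, Exit time tails from pairwise
decorrelation in hidden Markov chains, with applications to dynamical
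percolation, {\em Electron. J. Probab.} 17 (2012); arXiv:1111.6618.
\bibitem{HPS} A. Hammond, G. Pete and O. Schramm, Local time on the exceptional
set of dynamical percolation and the incipient infinite cluster, {\em Ann.
Probab.} 43 (2015); numbering as in arXiv:1208.3826.
\bibitem{KIIC} H. Kesten, The incipient infinite cluster in two-dimensional
percolation, {\em Probab. Theory Related Fields} 73 (1986).
\bibitem{K87} H. Kesten, Scaling relations for 2D-percolation, {\em Comm. Math.
Phys.} 109 (1987).
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, One-arm exponent for
critical 2D percolation, {\em Electron. J. Probab.} 7 (2002).
\bibitem{LERW} G. F. Lawler, O. Schramm and W. Werner, Conformal invariance of
planar loop-erased random walks and uniform spanning trees, {\em Ann. Probab.}
32 (2004).
\bibitem{Mar} K. Marton, A simple proof of the blowing-up lemma, {\em IEEE
Trans. Inform. Theory} 32 (1986).
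\bibitem{MNW} D. Mendelson, A. Nachmias and S. S. Watson, Rate of convergence
for Cardy's formula, {\em Comm. Math. Phys.} 329 (2014).
\bibitem{Nol} P. Nolin, Near-critical percolation in two dimensions, {\em
Electron. J. Probab.} 13 (2008).
\bibitem{OAI} OpenAI, An explicit exact Hausdorff gauge for SLE, preprint, 2026.
\bibitem{Rei} D. Reimer, Proof of the van den Berg--Kesten conjecture, {\em
Combin. Probab. Comput.} 9 (2000).
\bibitem{RT} C. A. Rogers and S. J. Taylor, Functions continuous and singular
with respect to a Hausdorff measure, {\em Mathematika} 8 (1961).
\bibitem{Sch} O. Schramm, Conformally invariant scaling limits: an overview and
a collection of problems, {\em Proc. ICM 2006}, Vol. I.
\bibitem{SS} O. Schramm and J. E. Steif, Quantitative noise sensitivity and
exceptional times for percolation, {\em Ann. of Math.} 171 (2010).
\bibitem{Smi} S. Smirnov, Critical percolation in the plane: conformal
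invariance, Cardy's formula, scaling limits, {\em C. R. Acad. Sci. Paris} 333
(2001).
\bibitem{TV} V. Tassion and H. Vanneuville, Noise sensitivity of percolation via
differential inequalities, {\em Proc. Lond. Math. Soc.} 126 (2023); numbering as
in arXiv:2011.04572.
\bibitem{TW} S. J. Taylor and J. G. Wendel, The exact Hausdorff measure of the
zero set of a stable process, {\em Z. Wahrsch. Verw. Gebiete} 6 (1966).
\end{thebibliography}

\end{document}
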